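\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\def\R{\mathbb R}\def\C{\mathbb C}
\def\fa{\mathfrak a}\def\fg{\mathfrak g}\def\fh{\mathfrak h}
\def\fk{\mathfrak k}\def\fl{\mathfrak l}\def\fm{\mathfrak m}
\def\fn{\mathfrak n}\def\fp{\mathfrak p}\def\fq{\mathfrak q}
\def\fs{\mathfrak s}\def\fu{\mathfrak u}
\def\nc{\mathrm{nc}}\def\ab{\mathrm{ab}}
\def\Ad{\mathrm{Ad}}\def\ad{\mathrm{ad}}
\def\SL{\mathrm{SL}}\def\GL{\mathrm{GL}}\def\SO{\mathrm{SO}}
\def\SU{\mathrm{SU}}\def\Sp{\mathrm{Sp}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lie}{Lie}
\def\inp#1#2{\langle#1,#2\rangle}

\begin{document}
\title{Rigidity of $L^p$-multipliers\\ on reductive symmetric spaces}
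\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G/H$ be a symmetric space of a simple Lie group, whose minimal $\sigma$-parabolic subgroups are not minimal parabolic. For $p\neq2$, every bounded operator on $L^p(G/H)$ that commutes with $G$, or just with a lattice, is shown to come from the finite covering $G/H\to G/N_G(\fh)$. A version of this holds for all unimodular algebraic homogeneous spaces.
\end{abstract}

\section*{Introduction}
Let $X=G/H$ be a reductive symmetric space. Its harmonic analysis is well understood for two classes of functions. For $L^2(X)$ there is the Plancherel theorem of Delorme \cite{Del} and of van den Ban and Schlichtkrull \cite{BSpl}. For test functions which are finite under a maximal compact subgroup $K$ there is the Paley--Wiener theorem \cite{BSpw}, whose final form rests on the estimates for intertwining operators and $c$-functions in \cite{BSc}. On both classes the Fourier transform provides a large algebra of multipliers.

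It is natural to ask how much of this carries over to $L^p(X)$ for $p\neq2$. Is the projection onto a discrete series bounded? Does the Laplacian have a resolvent? More generally, which bounded operators on $L^p(X)$ commute with $G$? For a Riemannian symmetric space, every sufficiently regular Weyl invariant holomorphic function on a suitable tube gives such an operator, by the theorem of Clerc and Stein \cite{CS} and its refinement by Anker \cite{Ank}.

In this paper we determine all these operators for a large class of non-Riemannian spaces, of arbitrary rank. Let $G$ be simple and let $P=MAN$ be a minimal $\sigma$-parabolic subgroup. We prove that \emph{if $M$ is not compact and $p\neq2$, then the only multipliers of $L^p(X)$ are those that come from the finite covering $G/H\to G/N_G(\fh)$.} For $H=N_G(\fh)$ they are the scalars. The same holds for operators which only commute with a lattice in $G$. In particular, no projection onto a discrete series is bounded on $L^p(X)$, and every non-scalar invariant differential operator has the whole complex plane as its $L^p$-spectrum.

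The closest earlier results that we know concern flat space. Fefferman \cite{Fef} used Besicovitch sets to show that the ball is not an $L^p$-multiplier. By his method, Kenig and Tomas \cite{KT} showed that certain second order operators with constant coefficients are invertible on $L^p(\R^n)$ only for $p=2$. Kobayashi and Nilsson \cite{KN} decided the boundedness of several Euclidean multipliers with large symmetry groups. For semisimple groups, Kakeya sets appear in the work of de la Salle \cite{dlS} on Schur multipliers, and Ganguly, Kr\"otz and Kuit \cite{GKK} showed that the Kunze--Stein phenomenon does not extend to symmetric spaces.

Our problem is not decided by the flat tangent space. De Sitter space and anti-de Sitter space of dimension $n\geq4$ have the same isotropy representation. The theorem applies to the second, whereas we show that the first has non-trivial multipliers for $p$ near $2$. We also construct multipliers on a class of tempered spaces. For the split groups of types $B$, $C$, $E_7$, $E_8$, $F_4$ and $G_2$ this gives a complete answer: non-trivial multipliers exist for some $p\neq2$ if and only if $L^2(X)$ is tempered. We do not know whether they exist for every space with compact $M$.

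The argument combines Fefferman's square function method with the local structure theorem for reductive group actions. The analytic part is in Section \ref{s:bes}. It does not involve symmetric spaces, and it also shows that the standard intertwining operators which make up the $c$-functions can fail to be bounded on $L^p$. The main result, Theorem \ref{t:main}, is stated in Section \ref{s:main}. In Section \ref{s:alg} it is derived from a theorem on all unimodular algebraic homogeneous spaces, spherical or not. The geometric input for that theorem is proved in Section \ref{s:lst}. Section \ref{s:ex} contains the existence results.

\section{Besicovitch sets and invariant operators}\label{s:bes}
Throughout, $1\leq p<\infty$ and $p'$ is the conjugate exponent. The measure of a set $E$ is denoted by $|E|$. The groups and spaces on which we integrate are locally compact and second countable.

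Let a group $G$ act continuously on a space $X$, preserving a Radon measure. We write $(g\phi)(x)=\phi(g^{-1}x)$ and $\inp\phi\psi=\int_X\phi\psi$. For compact sets $V,V'\subset X$ and a compactly supported probability measure $\mu$ on $G$, put
\[
a(\mu,V)=\sup_{x\in X}\mu\{g\mid x\in gV\},\qquad b(\mu,V')=|(\supp\mu)V'|.
\]
We call $V,V'$ a \emph{Besicovitch pair} if $\inf_\mu a(\mu,V)\,b(\mu,V')=0$, and the same holds with $V$ and $V'$ interchanged. Thus it must be possible to spread out the translates of either set while the corresponding translates of the other pile up. If $V,V'$ is such a pair then so is $gV,gV'$, as one sees by translating $\mu$ on the right.

The following is an abstract form of the argument in \cite{Fef}.

\begin{prop}\label{p:vanish}
Let $\Gamma\subset G$ be a closed subgroup such that $\Gamma\backslash G$ has an invariant probability measure. Let $p\neq2$ and let $T$ be a bounded operator on $L^p(X)$ which commutes with $\Gamma$. If $V,V'$ is a Besicovitch pair, then $\inp{T\phi}\psi=0$ for all continuous $\phi,\psi$ supported in $V,V'$, respectively.
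\end{prop}

\begin{proof}
We may assume $|\phi|,|\psi|\leq1$. The function $c(g)=\inp{Tg\phi}{g\psi}$ is continuous, bounded and left $\Gamma$-invariant. For $\mu$ as above put
\[
\Phi=\Big(\int|g\phi|^2\,d\mu(g)\Big)^{1/2},\qquad
\Psi=\Big(\int|g\psi|^2\,d\mu(g)\Big)^{1/2}.
\]
By the theorem of Marcinkiewicz and Zygmund \cite{MZ}, every bounded operator $T_0$ on $L^p(X)$ satisfies
$\|(\sum|T_0f_j|^2)^{1/2}\|_p\leq\|T_0\|\,\|(\sum|f_j|^2)^{1/2}\|_p$.
We apply this to $T_0=g_0^{-1}Tg_0$, where $g_0\in G$. Together with the inequalities of Cauchy--Schwarz and H\"older it gives
\[
\int|c(g_0g)|\,d\mu(g)\leq\|T\|\,\|\Phi\|_p\|\Psi\|_{p'},
\]
first for finitely supported $\mu$, and then in general by Riemann sums. Integration over $g_0$ yields
\begin{equation}\label{e:mean}
\int_{\Gamma\backslash G}|c|\leq\|T\|\,\|\Phi\|_p\|\Psi\|_{p'}.
\end{equation}

Assume $p>2$. We have $\|\Phi\|_2=\|\phi\|_2$ and $\Phi^2\leq a(\mu,V)$. Likewise $\|\Psi\|_2=\|\psi\|_2$, and $\Psi$ vanishes outside a set of measure $b(\mu,V')$. Hence
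\[
\|\Phi\|_p\leq a(\mu,V)^{\frac12-\frac1p}\|\phi\|_2^{2/p},\qquad
\|\Psi\|_{p'}\leq b(\mu,V')^{\frac12-\frac1p}\|\psi\|_2.
\]
The right side of (\ref{e:mean}) can therefore be made arbitrarily small, and $c=0$. For $p<2$, interchange $(\Phi,V,p)$ with $(\Psi,V',p')$.
\end{proof}

We need Besicovitch's construction in the plane. The family of lines in the proof is essentially that of Keich \cite{Kei}.

\begin{lemma}\label{l:plane}
Let $I,J\subset\R$ be disjoint compact intervals and let $r,\epsilon>0$. There exist $k\geq1$ and affine functions $\ell_1,\dots,\ell_k$ on $\R$ such that
\begin{enumerate}
\item[\rm(a)] $|\ell_i-\ell_j|>2r$ on $I$ whenever $i\neq j$;
\item[\rm(b)] the set $\bigcup_j\{(t,s)\mid t\in J,\ |s-\ell_j(t)|\leq r\}$ has area less than $\epsilon k$.
\end{enumerate}
\end{lemma}

\begin{proof}
After an affine change of $t$ we have $J\subset[0,1]$ and $I\subset[1+\delta,\infty)$ with $\delta>0$. Put $c=3r/\delta$ and consider the $k=2^m$ functions
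\[
\ell_e(t)=c\sum_{i=1}^me_i2^{m-i}(t-i/m),\qquad e\in\{0,1\}^m.
\]
For $t\in I$ the numbers $t-i/m$ decrease with $i$ and are at least $\delta$. If $e$ and $e'$ first differ at the index $i$, then
\[
|\ell_e(t)-\ell_{e'}(t)|\geq c\,(t-i/m)\Big(2^{m-i}-\sum_{j>i}2^{m-j}\Big)\geq3r.
\]
For $t\in[(j-1)/m,j/m]$ the terms with $i>j$ have total size at most $3c\,2^{m-j}/m$. The slice at $t$ of the set in (b) is therefore covered by $2^j$ intervals of length $6c\,2^{m-j}/m+2r$. The area is at most $(6c+4r)2^m/m$, and we take $m$ large.
\end{proof}

For a simply connected nilpotent Lie group $N$ we put $\fn^\ab=\fn/[\fn,\fn]$, and denote the natural homomorphism $N\to\fn^\ab$ by $n\mapsto[n]$.

\begin{prop}\label{p:nil}
Let $L$ be a connected semisimple Lie group without compact factors, acting on $N$ by automorphisms. Let $S$ be a space with a Radon measure, and let $N\rtimes L$ act on $N\times S$ through the first factor. Assume that $n_0,n_0'\in N$ and that $[n_0]-[n_0']$ is not fixed by $L$.

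Then $n_0,n_0'$ have compact neighborhoods $\Omega,\Omega'$ such that $\Omega\times D,\ \Omega'\times D'$ is a Besicovitch pair for all compact $D,D'\subset S$.
\end{prop}

\begin{proof}
Consider the functionals $t\in(\fn^\ab)^*$ for which there exist a nilpotent $Y\in\fl$ and $s\in(\fn^\ab)^*$ with
\begin{equation}\label{e:jordan}
s\circ Y=t,\qquad t\circ Y=0.
\end{equation}
Their span is $L$-invariant. Since $\fl$ is spanned by nilpotent elements, this span has non-zero intersection with each non-trivial irreducible submodule of $(\fn^\ab)^*$, and hence contains it. We can thus choose $Y,s,t$ as in (\ref{e:jordan}) with $t([n_0])\neq t([n_0'])$.

We regard $(t,s)$ as a surjective homomorphism $N\to\R^2$, with kernel $Z$. Choose $\Omega,\Omega'$ so that $t(\Omega),t(\Omega')$ lie in disjoint compact intervals $I,J$, and let $r>0$ bound $|s|$ on both sets. The situation is symmetric in $\Omega$ and $\Omega'$.

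Given $\epsilon>0$, let $\ell_j(t)=\alpha_j+\beta_jt$, $1\leq j\leq k$, be as in Lemma \ref{l:plane}. Choose $n_j\in N$ with $(t,s)(n_j)=(0,\alpha_j)$, and put $g_j=n_j\exp(\beta_jY)$. By (\ref{e:jordan}), the action of $g_j$ on $N$ covers the map
\[
(t,s)\mapsto(t,s+\ell_j(t)).
\]
Fix a continuous section $\zeta:\R^2\to N$. The compact set $E=\bigcup_jg_j\Omega'$ is contained in $C\zeta(\bar E)$, where $C\subset Z$ is compact and $\bar E$ is the image of $E$ in $\R^2$. We have $|\bar E|<\epsilon k$. Since $Z$ has polynomial growth, there is a compact set $F\subset Z$ of positive measure with $|FC|\leq2|F|$. Indeed, a suitable power of a compact neighborhood of $C\cup\{e\}$ will do.

Let $\mu$ be the distribution of $zg_j$, where $z\in F$ and $j\in\{1,\dots,k\}$ are uniform and independent. With compatible Haar measures on $Z$ and $N$,
\[
b(\mu,\Omega'\times D')\leq|FC|\,|\bar E|\,|D'|\leq2\epsilon k\,|F|\,|D'|.
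\]
On the other hand, let $n\in N$. If $n\in zg_j\Omega$, then $t(n)\in I$ and $|s(n)-\ell_j(t(n))|\leq r$. This holds for at most one $j$. If moreover $n\in z'g_j\Omega$, then $z^{-1}z'$ belongs to the conjugate of $Z\cap\Omega\Omega^{-1}$ by $g_j$. Conjugation by $g_j$ is a unipotent automorphism of $Z$, so it preserves Haar measure. Hence
\[
a(\mu,\Omega\times D)\leq\frac{|Z\cap\Omega\Omega^{-1}|}{k\,|F|}.
\]
The product of the two bounds is $\epsilon$ times a constant independent of $\epsilon$.
\end{proof}

As a first application we consider the principal series. Let $G$ be a connected simple Lie group with finite center, $K$ a maximal compact subgroup and $P=MAN$ a proper parabolic subgroup. For a finite dimensional unitary representation $\xi$ of $M$ and $\lambda\in i\fa^*$, let $C^\infty(P:\xi:\lambda)$ be the space of smooth functions on $G$ with $f(gman)=a^{-\lambda-\rho_P}\xi(m)^{-1}f(g)$. For a reductive Lie algebra $\fl$ we denote by $\fl_\nc$ the sum of its non-compact simple ideals, and by $L_\nc$ the corresponding analytic subgroup.

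\begin{thm}\label{t:KS}
Assume that $M$ is not compact. Let $T:C^\infty(P:\xi:\lambda)\to C^\infty(P:\xi':\lambda')$ be a continuous intertwining operator between two such representations, and assume that the support of its kernel in $G/P\times G/P$ has an interior point. Then $T$ is unbounded for the norm of $L^p(K)$, for every $p\neq2$.
\end{thm}

\begin{proof}
Suppose $T$ is bounded, and restrict functions to $\bar N$. For a compact neighborhood $\Omega$ of $e$ in $\bar N$ we obtain $\|Tf\|_{L^p(\Omega)}\leq C\|f\|_{L^p(\bar N)}$ for $f$ supported in $\Omega$. The operator $T$ commutes with conjugation by $a\in A$ up to a factor of modulus one. The estimate therefore holds for $a\Omega a^{-1}$ with the same constant, and so $T$ is bounded on $L^p(\bar N)$.

As $\xi$ and $\xi'$ are trivial on $M_\nc$, each matrix entry of $T$ commutes with $\bar N\rtimes M_\nc$. By Propositions \ref{p:vanish} and \ref{p:nil}, its kernel is supported on the pairs $(n,n')$ for which $[n]-[n']$ is fixed by $M_\nc$. This set has no interior point. Otherwise $\fm_\nc$ would act trivially on $\bar\fn^\ab$, hence on $\bar\fn$ and on its dual $\fn$, and it would be an ideal of $\fg$. Since $\bar N$ is open and dense in $G/P$, we have a contradiction.
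\end{proof}

\begin{rem}
If $\bar P$ is conjugate to $P$, the theorem applies to the standard intertwining operator $A(\bar P:P:\xi:\lambda)$ at every imaginary $\lambda$ where it is regular, since its kernel vanishes nowhere on the open orbit. This includes the minimal $\sigma$-parabolic subgroups with non-compact $M$. For them, estimates of the kind in \cite[Sect.~1]{BSc} cannot hold in $L^p$-norms, $p\neq2$, without a loss of derivatives.
\end{rem}

\section{Multipliers on symmetric spaces}\label{s:main}
Let $G$ be a connected non-compact simple Lie group with finite center, $\sigma\neq1$ an involution, $H$ an open subgroup of $G^\sigma$, and $X=G/H$. Let $\theta$ be a Cartan involution commuting with $\sigma$, let $K=G^\theta$, and write $\fg=\fk\oplus\fp=\fh\oplus\fq$ for the two eigenspace decompositions. The Killing form is denoted by $B$.

Fix a maximal abelian subspace $\fa_{\rm q}$ of $\fp\cap\fq$. A generic element of $\fa_{\rm q}$ defines a minimal $\sigma$-parabolic subgroup $P=MAN$, in which $MA$ is the centralizer of $\fa_{\rm q}$. We shall use the standard facts that $\sigma(N)=\bar N$, that $PH$ is open, and that $\fm_\nc\subset\fh$; see \cite{Bps}. The group $M$ is compact if and only if $\fm_\nc=0$, that is, if and only if $P$ is a minimal parabolic subgroup.

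\begin{lemma}\label{l:norm}
The normalizer in $\fg$ of a non-zero $\theta$-stable ideal of $\fh$ equals $\fh$.
\end{lemma}

\begin{proof}
The normalizer is $\fh+\fq'$, with $\fq'$ a $\theta$-stable $\fh$-submodule of $\fq$. Since $\fg$ is simple, $\fq'\neq\fq$. Let $\fq''$ be its orthocomplement in $\fq$. Then $B([\fq',\fq''],\fh)=0$, so $[\fq',\fq'']=0$. Hence $\fq'+[\fq',\fq']$ is a proper ideal of $\fg$, and $\fq'=0$.
\end{proof}

In particular $N_G(\fh)$ has Lie algebra $\fh$. It has finitely many components, so it contains $H$ with finite index. A \emph{multiplier} of $L^p(X)$ is a bounded operator which commutes with $G$. We call it \emph{trivial} if it has the form
\begin{equation}\label{e:trivial}
Tf(gH)=\sum_{n\in N_G(\fh)/H}c(n)f(gnH),
\end{equation}
with $c$ an $H$-bi-invariant function on $N_G(\fh)$. We can now state the main result.

\begin{thm}\label{t:main}
Assume that $M$ is not compact. Let $1\leq p<\infty$, $p\neq2$, and let $\Gamma$ be either $G$ or a lattice in $G$. Then every bounded operator on $L^p(X)$ which commutes with $\Gamma$ is a trivial multiplier.
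\end{thm}

The hypothesis holds for the real hyperbolic spaces $\SO_e(k,l)/\SO_e(k-1,l)$ with $k,l\geq2$ and $k+l\geq5$, and for their complex and quaternionic analogues with $k,l\geq2$. Examples of higher rank are $\SL(2n,\R)/\Sp(2n,\R)$ for $n\geq2$, and $\SL(k+l,\R)/\mathrm S(\GL(k,\R)\times\GL(l,\R))$ for $|k-l|\geq2$.

\begin{cor}
Assume that $M$ is not compact, and let $p\neq2$.
\begin{enumerate}
\item[\rm(a)] Let $D$ be a non-scalar invariant differential operator on $X$. Every closed $G$-invariant operator in $L^p(X)$ which extends $D|_{C_c^\infty(X)}$ has spectrum $\C$.
\item[\rm(b)] Let $\mathcal H\subset L^2(X)$ be a non-zero closed invariant subspace orthogonal to the most continuous part, for example a discrete series. The orthogonal projection onto $\mathcal H$ is unbounded for the $L^p$-norm.
\end{enumerate}
\end{cor}

\begin{proof}
A bounded inverse of $D-z$ would have the form (\ref{e:trivial}). For test functions $f$ of small support this gives $c(e)(D-z)f=f$, so that $D$ is a scalar. If the projection in (b) were bounded, it would have the form (\ref{e:trivial}) and preserve $C_c^\infty(X)$. But a test function orthogonal to the most continuous part is zero, by \cite[Thm.~15.1]{BSmc}.
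\end{proof}

For the following groups the hypothesis of Theorem \ref{t:main} is also necessary. The proof is given in Section \ref{s:ex}.

\begin{thm}\label{t:split}
Let $G$ be linear and split, of type $B_n$, $C_n$, $E_7$, $E_8$, $F_4$ or $G_2$. The following are equivalent.
\begin{enumerate}
\item[\rm(a)] $L^p(X)$ has a non-trivial multiplier for some $p\neq2$.
\item[\rm(b)] $L^2(X)$ is tempered.
\item[\rm(c)] $M$ is compact.
\end{enumerate}
\end{thm}

\section{Rigidity for algebraic homogeneous spaces}\label{s:alg}
We shall obtain Theorem \ref{t:main} from a result in which no involution occurs. In this section and the next, $G$ is a connected semisimple Lie group with finite center, and $P_0=M_0A_0U$ is a minimal parabolic subgroup. We assume that $H$ is unimodular and algebraic. By the latter we mean that $H$ is open in the stabilizer of a line in a finite dimensional real $G$-module $\mathcal V$. By Chevalley's theorem this includes the real algebraic subgroups. For a symmetric subgroup one can use the line $\R\sigma\subset\mathrm{End}(\fg)$.

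Let $X=G/H$, and let $\fh_x$ be the isotropy algebra of $x\in X$. The dimension of
\begin{equation}\label{e:generic}
\fh_x\cap\Ad(g)^{-1}\fu=\Ad(g)^{-1}(\fu\cap\fh_{gx})
\end{equation}
is minimal for $g$ in an open dense subset of $G$. We define $\fh_x^\flat$ to be the span of the spaces (\ref{e:generic}) for these $g$. As the spaces vary continuously there, any dense set of such $g$ gives the same span. We have $\fh^\flat_{gx}=\Ad(g)\fh^\flat_x$. Moreover, $\fh^\flat:=\fh^\flat_{eH}$ is stable under every automorphism of $\fg$ which preserves $\fh$. In particular it is an ideal of $\fh$, and we have a fibration
\[
\pi:X\to X^\flat:=G/N_G(\fh^\flat).
\]
Two points $x,y$ lie in the same fiber if and only if $\fh_x^\flat=\fh_y^\flat$.

\begin{thm}\label{t:general}
Let $1\leq p<\infty$, $p\neq2$, and let $\Gamma$ be either $G$ or a lattice in $G$. Every bounded operator $T$ on $L^p(X)$ which commutes with $\Gamma$ acts along the fibers of $\pi$. That is, $T$ commutes with multiplication by $F\circ\pi$ for every bounded Borel function $F$ on $X^\flat$.
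\end{thm}

For example, if $\fh$ is simple and has non-zero intersection with every conjugate of $\fu$, then $\fh^\flat=\fh$ and $T$ acts along the fibers of $G/H\to G/N_G(\fh)$.

The link with Section \ref{s:bes} is the following proposition, which is proved in the next section.

\begin{prop}\label{p:lst}
There exist a parabolic subgroup $Q=LN$ containing $P_0$, an open dense set $X^\circ\subset X$ and a relatively closed set $S\subset X^\circ$ with these properties.
\begin{enumerate}
\item[\rm(a)] The action map $N\times S\to X^\circ$ is a homeomorphism, and $L_\nc$ fixes every point of $S$.
\item[\rm(b)] Let $\nu:X^\circ\to N$ be the projection. If $\pi(x)\neq\pi(y)$, there exists $g\in G$ such that $gx,gy\in X^\circ$ and $[\nu(gx)]-[\nu(gy)]$ is not fixed by $L_\nc$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{t:general}]
The invariant measure on $X^\circ\simeq N\times S$ is $N$-invariant, so it is the product of a Haar measure and a Radon measure on $S$. Let $\pi(x)\neq\pi(y)$ and choose $g$ as in (b). By Proposition \ref{p:nil}, the points $gx,gy$ have neighborhoods which form a Besicovitch pair for $N\rtimes L_\nc$, hence for $G$. The same then holds for $x,y$. By Proposition \ref{p:vanish} and partitions of unity,
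\[
\inp{T\phi}\psi=0\quad\text{for }\phi,\psi\in C_c(X)\text{ with }\pi(\supp\phi)\cap\pi(\supp\psi)=\emptyset.
\]
For $E\subset X^\flat$ let $1_E$ denote multiplication by the characteristic function of $\pi^{-1}(E)$. Dominated convergence gives $1_{E'}T1_E=0$ for disjoint compact sets $E,E'$. By inner regularity, applied to one set at a time, this extends to disjoint Borel sets. Hence $T1_E=1_ET1_E=1_ET$ for every Borel set $E$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
We use the notation of Section \ref{s:main} and choose $P_0\subset P$. For $g\in P$ we have $\Ad(g)^{-1}\fu=\fu'\oplus\fn$, with $0\neq\fu'\subset\fm_\nc\subset\fh$. The space (\ref{e:generic}), with $x=eH$, is therefore non-zero for all $g$ in the open set $PH$. Thus $\fh^\flat\neq0$. It is $\theta$-stable, so Lemma \ref{l:norm} gives $N_G(\fh^\flat)=N_G(\fh)$, and $\pi$ is a finite covering.

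A bounded operator on an $L^p$-space which commutes with all bounded multiplications is itself a multiplication. We apply this to the matrix entries of $T$ in local trivializations of $\pi$. By Theorem \ref{t:general} we obtain
\[
Tf(x)=\sum_{\pi(y)=\pi(x)}c(x,y)f(y),
\]
with a bounded measurable function $c$ on $\{(x,y)\mid\pi(x)=\pi(y)\}$. This function is essentially unique, hence $\Gamma$-invariant. Its domain is a finite union of orbits $G/H'$, where $H'$ contains the non-compact group $H_e$. By Moore's theorem \cite{Moo}, a lattice in a simple group acts ergodically on its quotient by any non-compact closed subgroup. Hence $c$ is essentially constant on each orbit, which is (\ref{e:trivial}).
\end{proof}

\section{The local structure of $X$}\label{s:lst}
Here we prove Proposition \ref{p:lst}. Part (a) is a form of the local structure theorem of Brion, Luna and Vust \cite{BLV}. Real versions are due to Knop, Kr\"otz and Schlichtkrull \cite{KKS} and to Knop and Kr\"otz \cite{KK}. We go through the moment map construction used in those papers, because (b) depends on it.

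\begin{proof}[Proof of Proposition \ref{p:lst} {\rm(a)}]
Each $x\in X$ determines a line $\R v_x\subset\mathcal V$, whose stabilizer has Lie algebra $\fh_x$. Let $\mathcal C$ be the union of these lines. Consider the homogeneous real polynomials on $\mathcal V$ which are eigenvectors for $\Lie(P_0)$ and do not vanish identically on $\mathcal C$. As $G$ is connected, they form a multiplicative monoid. Their weights vanish on $\fm_0+\fu$ and are dominant elements of $\fa_0^*$.

Choose $f$ in this monoid so that its weight $\chi$ is orthogonal to as few restricted roots as possible. By taking products we see that every weight of the monoid is orthogonal to these roots. Define $Z\in\fa_0$ by $\chi=B(Z,\cdot)$, and let $Q=LN$ be the parabolic subgroup defined by $Z$. Then $f$ is an eigenvector for $\fl+\fn$, and all weights of the monoid vanish on $\fa_0\cap\fl_\nc$.

Put $X^\circ=\{x\mid f(v_x)\neq0\}$ and define $m:X^\circ\to\fg$ by
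\[
B(m(x),Y)=\frac{(Yf)(v_x)}{f(v_x)},\qquad(Y\in\fg).
\]
This map is equivariant for the identity component $Q_e$, and it takes values in $Z+\fn$. The map $n\mapsto\Ad(n)Z$ is a bijection $N\to Z+\fn$ with polynomial inverse. Hence $m(x)=\Ad(\nu(x))Z$ for a unique $\nu(x)\in N$. The set $S=\nu^{-1}(e)$ is $L_e$-stable, and $N\times S\to X^\circ$ is a homeomorphism.

Let $E$ be the space of restrictions of linear forms to the cone over $S$. Suppose that $\fl_\nc$ acts non-trivially on $E$. Then $\fa_0$ has a weight $\eta$ in $E^{\fu\cap\fl}$ which does not vanish on $\fa_0\cap\fl_\nc$. Take a basis of this weight space which is orthonormal for an $\fm_0$-invariant inner product, and let $h$ be the sum of its squares. It is a non-zero eigenvector for $\Lie(P_0)\cap\fl$, of weight $2\eta$. For large $k$ the function
\[
v_x\mapsto f(v_x)^k\,h(\nu(x)^{-1}v_x)
\]
extends to a homogeneous polynomial function on $\mathcal C$. It is an eigenvector for $\Lie(P_0)$ of weight $2\eta+k\chi$, and by complete reducibility it lifts to an element of the monoid. Since its weight does not vanish on $\fa_0\cap\fl_\nc$, this is a contradiction. Thus $L_\nc$ fixes $v_x$ for all $x\in S$, and so $\fl_\nc\subset\fh_x$.
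\end{proof}

For $x\in X^\circ$ we put $\fs(x)=\Ad(\nu(x))\fl_\nc$. Then
\begin{equation}\label{e:s}
\fs(x)\subset\fh_x\cap(\fl_\nc+\fn),\qquad \fu\cap\fh_x=\fu\cap\fs(x).
\end{equation}
It suffices to check this for $x\in S$. There every element of $\fu\cap\fh_x$ centralizes $m(x)=Z$, and hence lies in $\fu\cap\fl\subset\fl_\nc$.

Section \ref{s:bes} only detects the image of $\nu$ in $\fn^\ab$. The point of (b) is that this suffices, once all translates of the pair $(x,y)$ are taken into account.

\begin{proof}[Proof of Proposition \ref{p:lst} {\rm(b)}]
Let $x,y\in X$, and assume that $[\nu(gx)]-[\nu(gy)]$ is fixed by $L_\nc$ for all $g$ in the open dense set where $gx,gy\in X^\circ$. We shall prove that
\begin{equation}\label{e:goal}
\fs(gx)=\fs(gy)
\end{equation}
for these $g$. By (\ref{e:s}) this implies $\fu\cap\fh_{gx}=\fu\cap\fh_{gy}$, and hence $\fh_x^\flat=\fh_y^\flat$.

Let $G_\C$ be the simply connected group with Lie algebra $\fg_\C$. The objects $\nu(gx)$ and $\fh_{gx}$ depend only on the vector $gv_x$, so we may replace $G$ by the corresponding analytic subgroup of $G_\C$. For a non-zero rational function $F$ on $G_\C$ put $(YF)(g)=\frac d{dt}|_{t=0}F(\exp(-tY)g)$, and define $m_F(g)\in\fg_\C$ by $B(m_F(g),Y)=(YF)(g)/F(g)$.

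Put $F_x(g)=f(gv_x)$ and $F_y(g)=f(gv_y)$. The ring $\C[G_\C]$ is factorial and its units are constant. We write
\[
F_x=FF_x',\qquad F_y=FF_y',
\]
with $F_x'$ and $F_y'$ coprime. A connected group which preserves the line through a function also preserves the line through each of its factors. Hence $F$ is an eigenvector for $Q_e$ acting on the left, and for both $\exp\fh_x$ and $\exp\fh_y$ acting on the right. We shall recover $\fs(gx)$ and $\fs(gy)$ from this common factor.

Fix a Cartan subalgebra of $\fg_\C$ containing $\fa_0$, and a positive system compatible with $P_0$. Then $F$ is a highest weight vector for the left action, say of weight $\eta$. Call a simple root $\alpha$ \emph{adjacent} if it is not a root of $\fl_\C$ and is not orthogonal to all roots of $\fl_{\nc,\C}$. We claim that
\begin{equation}\label{e:adjacent}
\eta(\alpha^\vee)\neq0\quad\text{for every adjacent }\alpha.
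\end{equation}
Indeed, modulo $[\fn,\fn]$ we have
\[
m_{F_x/F_y}(g)=m(gx)-m(gy)\equiv[\log\nu(gx)-\log\nu(gy),Z].
\]
By the assumption, this element is the sum of an $\fl_\nc$-fixed vector of $\fn$ and an element of $[\fn,\fn]$. Both are orthogonal to the root space of $-\alpha$. By Zariski density this root space annihilates $F_x/F_y=F_x'/F_y'$, and so does the root space of $\alpha$. The quotient is thus left invariant under the copy of $\SL(2,\C)$ attached to $\alpha$. By coprimality $F_x'$ is an eigenvector for this group, and hence invariant. It follows that $\eta(\alpha^\vee)=\chi(\alpha^\vee)\neq0$, as claimed.

Write $\eta=B(Z',\cdot)$ and let $\fl'+\fn'$ be the parabolic subalgebra of $\fg_\C$ defined by $Z'$. It stabilizes the line $\C F$. We have $\fl'\supset\fl_\C$ and $\fn'\subset\fn_\C$. By (\ref{e:adjacent}) no simple root of $\fl'$ is adjacent, so $\fl_{\nc,\C}$ is an ideal of $\fl'$.

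Let now $gx,gy\in X^\circ$. Then $F(g)\neq0$ and $m_F(g)\in Z'+\fn'$, so that $m_F(g)=\Ad(n)Z'$ with $n\in\exp\fn'$. If $q\in\exp\fs(gx)$, then $q\in Q_e$ and $qg=gh$ with $h\in\exp\fh_x$. Therefore
\[
\Ad(q)m_F(g)=m_F(qg)=m_F(gh)=m_F(g).
\]
Together with (\ref{e:s}) this shows that
\[
\Ad(n)^{-1}\fs(gx)_\C\subset\fl'\cap(\fl_\nc+\fn)_\C=\fl_{\nc,\C}\oplus(\fl'\cap\fn_\C).
\]
The two summands commute and the second is nilpotent, so a semisimple subalgebra of the sum lies in the first. Comparing dimensions, we find $\fs(gx)_\C=\Ad(n)\fl_{\nc,\C}$. The same argument applies to $y$, with the same $n$, and (\ref{e:goal}) follows.
\end{proof}

\section{Existence of multipliers}\label{s:ex}
We return to the notation of Section \ref{s:main}. For a real valued $\kappa\in C_c(X)$ we consider the equivariant map
\[
W_\kappa f(g)=\int_X\kappa(g^{-1}x)f(x)\,dx.
\]
If it is bounded from $L^p(X)$ to $L^p(G)$ and from $L^{p'}(X)$ to $L^{p'}(G)$, then $W_\kappa^*W_\kappa$ is a multiplier of $L^p(X)$.

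Following Benoist and Kobayashi, for $Y\in\fh\cap\fp$ we denote by $\rho_\fg(Y)$, $\rho_\fh(Y)$ and $\rho_\fq(Y)$ the sums of the positive eigenvalues of $\ad Y$ on $\fg$, $\fh$ and $\fq$. For linear $G$ they prove that $L^2(X)$ is tempered if and only if $\rho_\fh\leq\rho_\fq$; see \cite[Thm.~4.1]{BK}. The next proof is a variant of Herz's majorization principle \cite{Her}.

\begin{prop}\label{p:schur}
Let $1<p<\infty$ and assume that $\max(p,p')\rho_\fh(Y)<\rho_\fg(Y)$ for all non-zero $Y\in\fh\cap\fp$. Then $L^p(X)$ has non-trivial multipliers.
\end{prop}

\begin{proof}
Put $e(uak)=a^{2\rho}$ according to the Iwasawa decomposition $G=UA_0K$, and let $\tau\in\{1/p,1/p'\}$. The spherical function $\varphi_\tau(g)=\int_Ke(kg)^\tau dk$ satisfies Harish-Chandra's estimate
\[
\varphi_\tau(\exp Y)\leq C(1+|Y|)^C\exp\big(-\min(\tau,1-\tau)\rho_\fg(Y)\big).
\]
The Jacobian of the Cartan decomposition of $H$ is $O(\exp\rho_\fh(Y))$, so $\varphi_\tau$ is integrable over $H$. Put $F_\tau(gH)=\int_He(gh)^\tau dh$. For a compact $K$-bi-invariant set $\Omega\subset G$, the product formula for $\varphi_\tau$ gives
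\[
\int_\Omega F_\tau(gH)\,dg=\int_\Omega\varphi_\tau\cdot\int_H\varphi_\tau<\infty.
\]
Thus $F_\tau$ is locally integrable on $X$. Also $F_\tau(bx)=e(b)^\tau F_\tau(x)$ for $b\in P_0$. Since $P_0$ has finitely many orbits on $X$, the function $w=F_{1/p}^p$ satisfies $F_\tau\asymp w^\tau$ almost everywhere, for both values of $\tau$.

Let $\kappa\geq0$ be non-zero and $K$-invariant. Writing $g=bk$ with $b\in P_0$ and $k\in K$, we find
\[
\int_X\kappa(g^{-1}x)w(x)^\tau dx=e(g)^\tau\int_X\kappa\,w^\tau\leq C\,e(g)^\tau.
\]
Since $e(gv^{-1})\leq Ce(g)$ for $v$ in a compact set, we also have, for $x=g_1H$,
\[
\int_G\kappa(g^{-1}x)e(g)^\tau dg=\int_X\kappa(vH)\int_He(g_1hv^{-1})^\tau dh\,d(vH)\leq C\,w(x)^\tau.
\]
H\"older's inequality and the first estimate, with $\tau=1/p$, give
\[
|W_\kappa f(g)|^p\leq C\,e(g)^{1/p'}\int_X\kappa(g^{-1}x)\,w(x)^{-1/p'}|f(x)|^p\,dx.
\]
By the second estimate, with $\tau=1/p'$, the map $W_\kappa$ is bounded on $L^p$. The same holds for $p'$. The multiplier $W_\kappa^*W_\kappa$ has a non-negative kernel function which is positive near the diagonal, so it is not trivial.
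\end{proof}

\begin{proof}[Proof of Theorem \ref{t:split}]
Assume that $M$ is not compact. Then (a) fails by Theorem \ref{t:main}. Let $0\neq Y\in\fm_\nc\cap\fp$. The intersections of $\fn+\bar\fn$ with $\fh$ and with $\fq$ are isomorphic as $\ad Y$-modules, and $Y$ centralizes $(\fm+\fa)\cap\fq$. Hence $\rho_\fh(Y)>\rho_\fq(Y)$, and (b) fails as well.

Assume now that $M$ is compact. Then $\fa$ is a split Cartan subalgebra, and $-\sigma|_\fa$ preserves the positive roots. The Dynkin diagram has no symmetries, so $\sigma=-1$ on $\fa$. It follows that $\sigma$ has trace $-r$ on $\fg$, where $r$ is the rank.

Let $0\neq Y\in\fh\cap\fp$, and let $d(c)$ be the multiplicity of the eigenvalue $c$ of $\ad Y$ on $\fq$ minus its multiplicity on $\fh$. For real $t$ the map $\sigma\exp(it\,\ad Y)$ is an automorphism of the compact form $\fk+i\fp$, necessarily inner. By a theorem of Serre \cite{Ser}, \cite{GGR}, an inner automorphism of a compact semisimple Lie algebra of rank $r$ has trace at least $-r$. As $\sum_cd(c)=r$, this says that
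\begin{equation}\label{e:serre}
\sum_cd(c)(1-\cos ct)\geq0.
\end{equation}
The mean value of the left side is $r-d(0)$, and $-d(0)$ is the trace of $\sigma$ on the centralizer of $Y$. This centralizer is the sum of $\R Y$ and a $\sigma$-stable reductive algebra of rank $r-1$. An involution of a reductive algebra has trace at least minus the rank, so $d(0)\leq r-2$. Thus the left side of (\ref{e:serre}) is not identically zero.

Integration against $t^{-2}dt$ now gives $\sum_cd(c)|c|>0$, that is, $\rho_\fh(Y)<\rho_\fq(Y)$. This implies (b). By compactness of the unit sphere in $\fh\cap\fp$, Proposition \ref{p:schur} applies for $p$ near $2$, and (a) follows.
\end{proof}

For general $G$, temperedness is not the dividing line. De Sitter space $\SO_e(n,1)/\SO_e(n-1,1)$ has compact $M$, and $\rho_\fh=(n-2)\rho_\fq$, so it is not tempered for $n\geq4$.

\begin{prop}\label{p:dS}
Let $X$ be de Sitter space of dimension $n\geq3$. Then $L^p(X)$ has non-trivial multipliers whenever $|1/p-1/2|<1/(4n-6)$.
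\end{prop}

\begin{proof}
Put $d=n-1$. We realize $X$ as the quadric $(x,x)=1$ in Minkowski space, and $G/K$ as a sheet of $(z,z)=-1$. Let $h\in C_c^\infty(\R)$ be real and non-zero, with vanishing moments of all orders less than $d$. We consider
\[
W_hf(z)=\int_Xh(-(x,z))f(x)\,dx,
\]
which is a map of the form $W_\kappa$. We use the horospherical coordinates $z=(v,t)$ and $x=(w,r)$, where $v,w\in\R^d$, $t>0$ and $r\neq0$. The invariant measures are $t^{-d-1}dv\,dt$ and $|r|^{-d-1}dw\,dr$, and
\[
-(x,z)=\frac{|v-w|^2+t^2-r^2}{2tr}.
\]
It suffices to treat the part $r>0$. For fixed $t,r$ the kernel is $k_R((v-w)/t)$, where $R=r/t$ and $k_R(v)=h((|v|^2+1-R^2)/2R)$. Let $C_p(R)$ be the norm of convolution by $k_R$ on $L^p(\R^d)$. By Minkowski's inequality, and Young's inequality on the multiplicative group, $W_h$ is bounded on $L^p$ if
\begin{equation}\label{e:young}
\int_0^\infty R^{-d/p'}C_p(R)\,\frac{dR}R<\infty.
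\end{equation}

The function $k_R$ vanishes for small $R$, and $\|k_R\|_1=O(R^{d-1})$. For large $R$ and $s\in\supp h$ put $\varrho(s)=(R^2-1+2Rs)^{1/2}$. Then $\varrho\asymp R$, $\varrho^{(j)}=O(R^{1-j})$, and
\[
\hat k_R(\xi)=R\int h(s)\,\varrho(s)^{d-2}J(\varrho(s)|\xi|)\,ds.
\]
Here $J(|\xi|)$ is the Fourier transform of the surface measure of the unit sphere. The function $J(u)$ and each of its derivatives are $O((1+u)^{-(d-1)/2})$. Since $h$ is the $d$-th derivative of a test function, we may integrate by parts $j$ times for $0\leq j\leq d$. This gives
\[
|\hat k_R(\xi)|\leq C\,R^{(d-1)/2}\,(|\xi|+1/R)^{j-(d-1)/2}.
\]
Taking the better of $j=0$ and $j=d$, we obtain $C_2(R)=O(R^{(d-1)/2})$. By interpolation, $C_p(R)=O(R^{(d-1)\max(1/p,1/p')})$. Hence (\ref{e:young}) holds for $p>2-1/d$, and $T=W_h^*W_h$ is a non-zero multiplier in the stated range.

The Laplacian $\Box$ of $X$ acts on the kernel by replacing $h$ with $\pm((1+s^2)h''+nsh')$, which satisfies the same moment conditions. Hence $T\Box$ is bounded for the $L^2$-norm. If $T$ were trivial, then $\|T\Box f\|_2$ would be a fixed positive multiple of $\|\Box f\|_2$ for test functions $f$ of small support. This is impossible, so $T$ is not trivial.
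\end{proof}

\end{document}
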